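\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cantor}{\{0,1\}^{\NN}}
\newcommand{\dg}{\mathbf{d}}
\newcommand{\cone}[1]{\mathcal{C}_{#1}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\msg}{msg}
\DeclareMathOperator{\inter}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Minimal subshifts of finite type up to orbit equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the topological orbit equivalence classes of minimal
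multidimensional subshifts of finite type (SFTs). A minimal Cantor system is
orbit equivalent to a minimal $\ZZ^2$ SFT if and only if its dimension group
modulo infinitesimals has a presentation in which strict positivity is
recursively enumerable. The SFT can be taken aperiodic and of polynomial word
complexity. This yields characterizations of the frequency modules and of the
simplices of invariant measures of minimal SFTs. We also construct a single SFT
whose minimal subsystems meet every orbit equivalence class, and we determine
their Turing spectra.
\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

A subshift is a closed, translation-invariant set of colorings of $\ZZ^d$ by a
finite alphabet. It is a subshift of finite type (SFT) if it can be defined by
finitely many forbidden patterns, and it is effective if it can be defined by a
recursively enumerable set of them.

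How far does the simplicity of a subshift restrict its behavior? Pavlov and
Vanier \cite{PV} took up this question by comparing word complexity with the
Turing spectrum, the set of Turing degrees of points. Their basic example is
the Sturmian subshift $S_\alpha$, whose spectrum is the cone above $\alpha$.
For SFTs in dimension $d\geq2$, a recurring answer is that computability is the
only restriction. This is so for entropies \cite{HM}, for factors of subactions
\cite{Hoc,AS,DRS}, also in the minimal case \cite{DR}, and for Turing spectra
containing $\mathbf 0$ \cite{JV}.

Each of these results describes one invariant, or finds a given system inside a
larger SFT. Here we describe the minimal SFTs themselves, up to homeomorphisms
which send orbits onto orbits. For minimal $\ZZ^d$-actions on the Cantor set,
this relation, called orbit equivalence, has a complete invariant
\cite{GPS,GMPS}. It is the ordered group $G(X)$ generated by the measures of the
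clopen sets, viewed as functions of the invariant measure. Call such a group
effective if it has a sequence of generators whose strictly positive integer
combinations can be recursively enumerated. (Formal definitions are in
Section~\ref{S:defs}.) Our main result is the following.

\begin{restatable*}{theorem}{thmMain}\label{thm:main}
For a minimal Cantor system $Y$, the following are equivalent.
\begin{enumerate}
\item $Y$ is orbit equivalent to a minimal effective subshift, in some
dimension.
\item $G(Y)$ is effective.
\item $Y$ is orbit equivalent to a minimal aperiodic $\ZZ^2$ SFT with
polynomial complexity.
\end{enumerate}
Moreover, every effective reduced dimension group is isomorphic to $G(X)$ for
some SFT $X$ as in (3).
\end{restatable*}

A $\ZZ^2$ SFT can be extended constantly in further directions without changing
its orbits. So the list of classes of minimal SFTs is the same in every
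dimension $d\geq 2$, although our examples are aperiodic only for $d=2$.

When $X$ is uniquely ergodic, $G(X)$ is the subgroup of $\RR$ generated by the
frequencies of patterns, known as the frequency module.

\begin{restatable*}{corollary}{corFreq}\label{cor:freq}
A subgroup of $\RR$ is the frequency module of an infinite, minimal, uniquely
ergodic $\ZZ^2$ SFT if and only if it is dense, contains $1$, and is generated
by a uniformly computable sequence of reals. In particular, $S_\alpha$ is orbit
equivalent to a minimal $\ZZ^2$ SFT if and only if
$\mathbf 0\in\Sp(S_\alpha)$.
\end{restatable*}

For instance, local rules can force the frequency module to be exactly
$\ZZ+\pi\ZZ$, or $\QQ$, or the group of all real algebraic numbers.

Every metrizable Choquet simplex is the simplex of invariant measures of a
minimal subshift \cite{Dow}. For SFTs, the finite-dimensional images of this
simplex were studied in \cite{CGHU}, where arbitrary computable convex sets are
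obtained. We can identify the simplex itself.

\begin{restatable*}{corollary}{corSimplex}\label{cor:simplex}
A nonempty Choquet simplex is affinely homeomorphic to the simplex of invariant
measures of a minimal $\ZZ^2$ SFT if and only if it is affinely homeomorphic to
an effectively closed convex subset of $[0,1]^\NN$.
\end{restatable*}

The classes which contain no minimal SFT still occur inside an SFT, and a single
SFT serves for all of them. The Turing spectrum then records how far a class is
from being effective.

\begin{restatable*}{theorem}{thmUniversal}\label{thm:universal}
There is an aperiodic $\ZZ^2$ SFT $U$ with polynomial complexity, which is a
disjoint union of minimal subshifts, with the following property. For every
minimal Cantor system $Y$ and every Turing degree $\dg$, some minimal subsystem
of $U$ with spectrum $\cone{\dg}$ is orbit equivalent to $Y$ if and only if
$G(Y)$ is $\dg$-effective. In particular, every minimal Cantor system is orbit
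equivalent to a subsystem of $U$.
\end{restatable*}

The closest earlier constructions are the fixed-point tilings of Durand,
Romashchenko and Shen \cite{DRS}, whose method of self-simulation we use, the
minimal version of Durand and Romashchenko \cite{DR}, and the general soficity
theorem of \cite{CGPV}. These produce extensions, and an extension usually has a
larger group $G$. There are two reasons for this, and the proof deals with them
separately.

The first is geometric. A hierarchy of square grids creates rational frequencies
with arbitrarily large denominators, which a group such as $\ZZ+\pi\ZZ$ does not
contain. We use instead a hierarchy of rectangles which do not form grids. Its
counting matrices are surjective on suitable integer lattices, and so impose no
arithmetic condition on frequencies. The hierarchy can also wait indefinitely
for instructions, so that no time bound on the presentation of $G$ is needed.

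The second is that the computation which enforces a hierarchy has patterns of
its own. Their frequencies are usually infinite sums over all levels, and there
is no reason for them to lie in $G$. We arrange the computation so that the
number of occurrences of each decorated tile is determined by the undecorated
tile three levels higher. The same property gives minimality.

Section~\ref{S:defs} contains definitions, and Section~\ref{S:restrict} the
necessity of effectiveness. The hierarchy is built in Section~\ref{S:hier} and
enforced by local rules in Section~\ref{S:sft}. The results above are deduced in
Section~\ref{S:final}.

\section{Definitions}\label{S:defs}

\subsection{Subshifts and complexity}
We write $\sigma$ for the shift action on $\A^{\ZZ^d}$. A subshift is
\textbf{aperiodic} if no point is fixed by a nonzero translation, and
\textbf{minimal} if it is nonempty and all its points contain the same patterns.
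For $d=2$, $c_n(X)$ is the number of $n\times n$ patterns occurring in $X$, and
$X$ has \textbf{polynomial complexity} if $c_n(X)=O(n^C)$ for some $C$.

\subsection{Computability}
A subset of $\cantor$ or $[0,1]^\NN$ is \textbf{effectively closed} if its
complement is a recursively enumerable union of basic open sets. The
\textbf{Turing spectrum} $\Sp(X)$ is the set of degrees of points of $X$, and
the \textbf{cone} $\cone{\dg}$ is the set of degrees greater than or equal to
$\dg$. A subshift is \textbf{$\dg$-effective} if it is defined by a set of
forbidden patterns which is recursively enumerable in $\dg$.

\subsection{Dimension groups and orbit equivalence}
Let $K$ be a nonempty metrizable Choquet simplex, and let $\Aff(K)$ be the space
of continuous affine real functions on $K$, with the uniform norm. By a
\textbf{reduced dimension group} we mean a countable dense subgroup
$G\subset\Aff(K)$ containing $1$, ordered by declaring $g>0$ when $g$ is
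strictly positive on $K$. Isomorphisms must preserve the order and the unit $1$.

We use the following standard facts \cite{EHS,Eff}. These groups are exactly the
countable, simple, noncyclic dimension groups with order unit and without
nonzero infinitesimals. The simplex $K$ is the space of \textbf{states} of $G$,
i.e.\ of positive unital homomorphisms $G\to\RR$. Finally, $G$ is an inductive
limit of groups $\ZZ^{d_n}$, with the coordinatewise order and with order units,
along positive unital maps.

\begin{definition}
A reduced dimension group is \textbf{$\dg$-effective} if it has a generating
sequence $(g_i)$ such that the set of finitely supported integer sequences
$(n_i)$ with $\sum n_ig_i>0$ is recursively enumerable in $\dg$. It is
\textbf{effective} if it is $\mathbf 0$-effective.
\end{definition}

Equality in $G$ is not required to be decidable.

A \textbf{minimal Cantor system} is an action of some $\ZZ^d$, $d\geq1$, by
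homeomorphisms of the Cantor set, all of whose orbits are dense. Two such
systems are \textbf{orbit equivalent} if a homeomorphism maps the orbits of one
onto the orbits of the other. Let $M(Y)$ be the simplex of invariant probability
measures of $Y$, and put
\[
G(Y)=\Big\{\mu\mapsto\int\phi\,d\mu\ :\ \phi\in C(Y,\ZZ)\Big\}\subset\Aff(M(Y)).
\]

\begin{theorem}[\cite{HPS,GPS,GMPS}]\label{thm:gmps}
For every minimal Cantor system $Y$, the group $G(Y)\subset\Aff(M(Y))$ is a
reduced dimension group. Two minimal Cantor systems $Y,Y'$ are orbit equivalent
if and only if $G(Y)\cong G(Y')$.
\end{theorem}

This group is denoted $D_m$ in \cite[Section 2]{GMPS}, where the actions need
not be free or of the same dimension.

\section{Restrictions imposed by local rules on the dimension group}
\label{S:restrict}

\begin{lemma}\label{lem:necessary}
If $X$ is an infinite minimal $\dg$-effective subshift, then $G(X)$ is
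$\dg$-effective.
\end{lemma}
\begin{proof}
The indicator functions of the cylinders of the full shift give a generating
sequence. Let $\phi$ be an integer combination of them. Then
$\int\phi\,d\mu>0$ for all $\mu\in M(X)$ if and only if, for some $n$, the
function $\sum_{z\in[0,n)^d}\phi\circ\sigma^z$ is strictly positive on $X$.
Indeed, if for every $n$ there is a point where it is not, a limit of the
corresponding empirical measures is invariant and has $\int\phi\,d\mu\leq0$. The
converse is clear. The second condition says that some member of a computable
sequence of clopen sets is disjoint from $X$. By compactness, this is
recursively enumerable in $\dg$.
\end{proof}

\section{Realizing dimension groups by hierarchies of rectangles}\label{S:hier}

Fix a large integer $L_0$ and let $L_{k+1}=L_k^{100}$. When working at level $k$
we write $L=L_k$ and $N=L_{k+1}/L_k$. To every $\rho\in\cantor$, which we call a
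\textbf{stream}, we will associate finite sets $A_k$ of types of rectangles, and
a dissection of each type of level $k+1$ into rectangles of level $k$.

\subsection{Tiles}
A \textbf{subdivision} of level $k$ is a nonempty finite sequence $u$ of
integers in $[L,2L)$. Its sum is written $\|u\|$, and $[L]^j$ denotes $j$ copies
of $L$. A \textbf{type} is a rectangle with each side cut into \textbf{edges} by
a subdivision, read from left to right or from bottom to top. The set $A_k$
consists of the following types.
\begin{itemize}
\item The \textbf{squares} $Q_{k,c}$, of size $L\times L$, with a \textbf{color}
$1\leq c\leq C_k$. The number $C_k\leq L$ is defined below. We call $Q_{k,1}$
\textbf{blank}.
\item The \textbf{plain} types $P(e,e')$, of size $e\times e'$ with
$e,e'\in[L,2L)$, having one edge on each side. We identify $P(L,L)$ with the
blank square.
\item The \textbf{adapters} $H(u,v)$, where $u\neq v$ and $\|u\|=\|v\|<9L$, and
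their transposes. The type $H(u,v)$ has height $L$, bottom side $u$ and top side
$v$.
\end{itemize}
The \textbf{mirror} of $a=H(u,v)$ is $\bar a=H(v,u)$, and similarly for
transposes. For other types, $\bar a=a$. Writing out their parameters, we number
the types by some of the integers in $[1,L^{20}]$.

A \textbf{tile} is an integer translate of a type. A tiling is
\textbf{edge-to-edge} if any two edges which overlap in a segment coincide. A
\textbf{patch} is an edge-to-edge tiling of a rectangle. Two subdivisions $U,V$
define a patch of plain tiles, the \textbf{grid} $U\times V$.

\begin{lemma}\label{lem:bridge}
If $\|U\|=\|V\|$, there is a patch with bottom side $U$ and top side $V$,
consisting of two rows of height $L$ of plain tiles and adapters.
\end{lemma}
\begin{proof}
View $U$ and $V$ as sets of cut points in $[0,w]$, where $w=\|U\|$. Let
$n=\max(0,\lfloor w/(3L)\rfloor-1)$, $t_0=0$ and $t_{n+1}=w$. For
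$1\leq i\leq n$, let $t_i$ be the first cut point $\geq 3iL$ of $U$ if $i$ is
even, and of $V$ if $i$ is odd. Then $3iL\leq t_i<3iL+2L$. So every gap
$[t_i,t_{i+1}]$ has length at least $L$, and any one or two consecutive gaps
have total length less than $9L$. Cut each gap into pieces of length $L$ and a
last piece with length in $[L,2L)$, and call the resulting subdivision $Z$.

The points $t_i$ with $i$ even split $U$ and $Z$ into blocks $u,z$ with
$\|u\|=\|z\|<9L$. Over each block we place $H(u,z)$, or plain tiles if $u=z$.
This is the first row. The second joins $Z$ to $V$ in the same way, using the
$t_i$ with $i$ odd.
\end{proof}

We call this patch the \textbf{bridge} from $U$ to $V$. Each of its tiles can be
found from $w$ and the nearby cut points of $U$ and $V$.

We next embed every type $a$ in a patch $I(a)$, called an \textbf{island}, whose
four sides are $[L]^{1000}$. The \textbf{brick} of $a$ is $a$ itself if $a$ is
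not an adapter. The brick of $H(u,v)$ is $H(u,v)$ with $H(v,u)$ on top of it,
and similarly for transposes. Opposite sides of a brick are equal, so we can
form an array of copies of it whose width and height lie in $(981L,990L]$.
Extend this array upward and to the right by grids, to get a patch of size
$996L\times996L$ whose opposite sides are still equal. Below it put the bridge
from $[L]^{996}$ to its bottom side, and above it the mirror image of that
bridge. Do the same on the left and right, and fill the corners with blank
squares. The result is $I(a)$. More than half of its area is covered by the
array of bricks.

Let $I^-(a)$ be obtained from $I(a)$ by replacing one brick by the grid with the
same sides. In both islands, every adapter occurs as often as its mirror.

\subsection{Layouts}
Each type of level $k+1$ has a \textbf{layout}, which is a patch of level $k$ of
the same size. We first define a base layout and then modify it.

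For $\ell\in[L_{k+1},2L_{k+1})$, write $\ell=jL+r$ with $0\leq r<L$, and set
\[
\tau(\ell)=[L]^{j-2}\,(L+r)\,(L).
\]
Extend $\tau$ to subdivisions by concatenation. The base layout of a square or
plain type of size $\ell\times\ell'$ is the grid $\tau(\ell)\times\tau(\ell')$.

For $H(u,v)$, write $\tau(u)=[L]^{N-2}\,U\,(L)$ and
$\tau(v)=[L]^{N-2}\,V\,(L)$. The base layout has $N$ rows of height $L$. The
first $N-3$ are plain and follow $\tau(u)$, and the last is plain and follows
$\tau(v)$. The other two rows consist of $N-2$ columns of blank squares, a
bridge from $U$ to $V$, and one more column of blank squares. If $u$ precedes
$v$ lexicographically we use the bridge of Lemma~\ref{lem:bridge}, and otherwise
the mirror image of the bridge used for $H(v,u)$. Transposed adapters have
transposed base layouts.

Every base layout has at its lower left corner an array of blank squares, which
we index by $(i,j)$ with $1\leq i,j\leq N-3$. In rows $L+2$ to $L+1001$,
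starting at column $L+2$, reserve $L^{20}+1$ consecutive blocks of
$1000\times1000$ squares. In \emph{every} layout, and for every $a\in A_k$, we
replace the block whose index is the number of $a$ by $I(a)$. The last block is
called the \textbf{socket}. The squares $(i,j)$ with $2L<i,j\leq N-3$ form the
\textbf{core}.

The socket and the core are changed only in the layouts of the squares
$Q_{k+1,c}$. This is governed by an \textbf{instruction}, which is a nonempty
list $\pi_1,\dots,\pi_r$ of nonempty finite sequences of colors of level $k$.
We set $C_0=1$ and $C_{k+1}=r+2L^{20}$.
\begin{itemize}
\item For $c\leq r$, the core of $Q_{k+1,c}$ is colored in reading order by
repeating $\pi_c$, and the socket stays blank.
\item The other $2L^{20}$ colors have the same core as color $1$. Two of them
are assigned to each $j\in[1,L^{20}]$. If $j$ is the number of $a\in A_k$, their
sockets hold $I(a)$ and $I^-(a)$ respectively. Otherwise their sockets stay
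blank.
\end{itemize}
The \textbf{idle} instruction has $r=C_k$ and $\pi_c=(c)$ for all $c$.

The instruction at step $k$ is read from $\rho_0\cdots\rho_k$. Fix a standard
coding of lists of sequences of integers by integers $t\geq3$. If $\rho_k=0$,
and this $0$ is immediately preceded by a maximal run of $t$ ones, and $t$ codes
an instruction with colors in $[1,C_k]$, then we use that instruction. In all
other cases the step is idle. As $r\leq\max(C_k,k)$, we have
$C_{k+1}\leq L_{k+1}$.

The following properties are immediate from the construction, when $L_0$ is
large.
\begin{enumerate}
\item[(P1)] The sides of the layout of $a$ are the images under $\tau$ of the
sides of $a$. A tile along a side of the layout is plain and has thickness $L$
perpendicular to that side. It is blank if it touches an endpoint of an edge of
$a$.
\item[(P2)] Every layout contains every type of $A_k$.
\item[(P3)] The first $L+1$ rows of a layout have height $L$ and form a grid.
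Likewise, the first $L+1$ columns have width $L$ and form a grid.
\item[(P4)] The squares $Q_{k,c}$ cover a proportion at least $1-1/L$ of every
layout.
\item[(P5)] Given $L_0$, $\rho_0\cdots\rho_k$, a type $a\in A_{k+1}$ and a unit
cell of $a$, the tile of the layout containing that cell can be found in time
polynomial in $\log L$.
\end{enumerate}
For (P5), note that an island has at most $10^6$ tiles, and that a side of a
type has at most $8$ edges, so that the cut points of its image under $\tau$ are
given by explicit formulas.

\subsection{Counting tiles}
For $x\in\RR^{A_k}$, let
\[
\area(x)=\sum_a\area(a)\,x(a),\qquad \|x\|=\sum_a\area(a)\,|x(a)|.
\]
Let $[a]$ be the basis vector of $a$. Let $M_k:\RR^{A_{k+1}}\to\RR^{A_k}$ send
$[a]$ to the vector counting the tiles of each type in the layout of $a$, and
put $M_{k,m}=M_k\cdots M_{m-1}$. These maps preserve area and do not increase
the norm. Define
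\[
W_k=\{x\in\ZZ^{A_k}: x(a)=x(\bar a)\text{ for all }a\},\qquad
V_k=\{x\in W_k\otimes\RR:\area(x)=1\},
\]
and $q_{k,c}=[Q_{k,c}]/L_k^2\in V_k$. The distinct count vectors of bricks form
a basis of $W_k$.

\begin{lemma}\label{lem:linear}
For every stream and every $k\geq0$, the following hold.
\begin{enumerate}
\item $M_kW_{k+1}=W_k$.
\item The points $M_kq_{k+1,c}$, $1\leq c\leq C_{k+1}$, affinely span $V_k$.
\item If step $k$ is idle, then for $c\leq C_k$,
\[
M_kq_{k+1,c}=\theta_kq_{k,c}+(1-\theta_k)z_k,
\]
where $1-1/L_k\leq\theta_k<1$, the vector $z_k\in V_k$ is nonnegative, and
neither depends on $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Outside islands, adapters occur only in the bridge of the layout of an
adapter $a$, and the bridges of $a$ and $\bar a$ are mirror images. Hence
$M_kW_{k+1}\subseteq W_k$.

Conversely, let $\ell=L_{k+1}+L$ and $e,e'\in[L,2L)$. The terms of
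$\tau(\ell+e)$ are those of $\tau(\ell)$ together with one more term $e$.
Therefore $M_k$ maps
\[
[P(\ell+e,\ell+e')]-[P(\ell+e,\ell)]-[P(\ell,\ell+e')]+[P(\ell,\ell)]
\]
to $[P(e,e')]$, since the four layouts undergo the same modifications and these
cancel. Next, the difference of the two squares with sockets $I(a)$ and $I^-(a)$
is mapped to the count vector of the brick of $a$, minus a sum of plain types.
So the image contains a basis of $W_k$.

(2) Choose one type $a$ for each element of the basis of $W_k$. Consider the
matrix giving the proportion of the area of $I(a)$ contributed by each basis
element. It is stochastic, with diagonal entries greater than $1/2$, and so is
invertible. Thus the count vectors of these islands form a basis of
$W_k\otimes\RR$. They have equal areas, so their differences span the kernel of
$\area$. These differences are multiples of differences of the points
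$M_kq_{k+1,c}$.

(3) The layouts in question differ only in the color of the core, which covers a
proportion $\theta_k=(N-2L-3)^2/N^2$.
\end{proof}

It is convenient to add a level $-1$, with $W_{-1}=\ZZ$, $V_{-1}=\{1\}$ and
$M_{-1}=\area$. Part (1) remains true for $k=-1$, because $L_0^2$ and
$(L_0+1)^2$ are coprime.

The \textbf{frequency space} of $\rho$ is the compact convex set
\[
F_\rho=\{(x_k)_{k\geq0}\ :\ x_k\in\RR_{\geq0}^{A_k},\ \area(x_k)=1,\
x_k=M_kx_{k+1}\}.
\]
Let $G_\rho\subset\Aff(F_\rho)$ be the group generated by the coordinates
$x_k(a)$. For $k\leq m$, let $\Delta_{k,m}\subset V_k$ be the convex hull of the
points $M_{k,m}q_{m,c}$. Applying (P4) to $x_m=M_mx_{m+1}$ gives
\begin{equation}\label{eq:close}
\operatorname{dist}(x_k,\Delta_{k,m})\leq2/L_m\qquad\text{for all }x\in F_\rho.
\end{equation}
In particular, $x_k\in V_k$.

\subsection{Choosing the stream}

\begin{theorem}\label{thm:stream}
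Let $G\subset\Aff(K)$ be a $\dg$-effective reduced dimension group. There are a
stream $\rho$ of degree $\dg$ and an affine homeomorphism $f:K\to F_\rho$ such
that $G=\{g\circ f:g\in G_\rho\}$.
\end{theorem}

We build $\rho$ and $f$ together by finite extensions. We first describe the
frequencies which remain available while the hierarchy waits for its next
instruction.

Let $\eta$ be a binary word of length $m$ ending in $0$, and consider the stream
$\eta0^\omega$, in which all steps $j\geq m$ are idle. For $-1\leq k<m$ and
$c\leq C_m$, let
\[
p_{k,c}=\lim_{j\to\infty}M_{k,j}q_{j,c}.
\]
By Lemma~\ref{lem:linear}(3), consecutive terms differ by at most $2/L_j$. So
the limit exists, is nonnegative, and is computable from $\eta,k,c$. The same
lemma gives
\begin{gather}
\|p_{k,c}-M_{k,m}q_{m,c}\|\leq4/L_m,\label{eq:drift}\\
p_{k,c}-p_{k,c'}=\Big(\prod_{j\geq m}\theta_j\Big)M_{k,m}(q_{m,c}-q_{m,c'}),
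\label{eq:homothety}
\end{gather}
and the infinite product is positive.

Let $\Pi(\eta,k)$ be the convex hull of the $p_{k,c}$, $c\leq C_m$. By
\eqref{eq:homothety} and Lemma~\ref{lem:linear}(1)--(2), it has nonempty
interior in $V_k$. Also $\Pi(\eta,k)\subseteq\Pi(\eta0,k)$, and
$M_{k,k'}\Pi(\eta,k')=\Pi(\eta,k)$ for $k\leq k'<m$.

We regard an element of $W_k\otimes G$ as an affine map $K\to W_k\otimes\RR$
with coordinates in $G$. A \textbf{condition} is a triple $(\eta,k,f)$, with
$\eta$ and $k$ as above and $f\in W_k\otimes G$, such that
\[
f(K)\subset\inter\Pi(\eta,k)\subset V_k.
\]
For example, $(0,-1,1)$ is a condition. The next lemma removes unwanted
frequencies.

\begin{lemma}\label{lem:cut}
Let $(\eta,k,f)$ be a condition, and let $\phi:W_k\to\ZZ$ be a homomorphism with
$\phi\circ f>0$. Then there is a condition $(\eta',k,f)$, with $\eta'$ properly
extending $\eta$, such that $\phi>0$ on $\Delta_{k,|\eta'|}$.
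\end{lemma}
\begin{proof}
The compact set $f(K)$ lies in the open subset
$O=\inter\Pi(\eta,k)\cap\{\phi>0\}$ of $V_k$. Covering it by small simplices, we
find $y_1,\dots,y_r\in O$, each a rational convex combination of the $p_{k,c}$,
whose convex hull contains $f(K)$ in its interior. Let $\pi_i$ be a sequence in
which the proportions of the colors are the coefficients of $y_i$. Let $t$ code
$\pi_1,\dots,\pi_r$, and put $\eta'=\eta0^j1^t0$ and $m'=|\eta'|$. The last new
step executes this instruction, and the other new steps are idle.

Let $j\to\infty$. Then $M_{k,m'-1}q_{m'-1,c}\to p_{k,c}$ for each color $c$ of
the instruction, and the core fills a proportion of the layout tending to $1$.
So $M_{k,m'}q_{m',i}$ tends to $y_i$ for $i\leq r$, and to $y_1$ uniformly for
$i>r$. By \eqref{eq:drift}, the same holds for the points defining
$\Pi(\eta',k)$. Both required properties are stable under small perturbations of
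the $y_i$, so they hold for large $j$.
\end{proof}

The following lemma extends $f$ to a higher level, keeping its coordinates in
$G$, and makes a prescribed element of $G$ one of them.

\begin{lemma}\label{lem:lift}
Let $(\eta,k,f)$ be a condition and let $g\in G$. There are a condition
$(\eta0^j,k',f')$ with $k'>k$, and an isomorphism
$W_{k'}\cong W_k\oplus\ZZ^r$ under which $M_{k,k'}$ is the first projection,
such that $f'=(f,g,g_2,\dots,g_r)$ for some $g_2,\dots,g_r\in G$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:partition}
f=\sum_{i=1}^ph_iy_i,\quad\text{with }y_i\in\inter\Pi(\eta,k),\quad
h_i\in\Aff(K),\quad h_i\geq0,\quad\sum h_i=1.
\end{equation}
Write $G=\varinjlim\ZZ^{d_n}$, and let $S_n$ be the finite-dimensional simplex
of states of $\ZZ^{d_n}$, so that $K=\varprojlim S_n$. For large $n$, $f$ is the
image of compatible elements $f_n\in W_k\otimes\ZZ^{d_n}$ whose area is the
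order unit. The compact sets $f_n(S_n)\subset V_k$ decrease to $f(K)$, so one of
them lies in $\inter\Pi(\eta,k)$. Take for the $y_i$ the images of the vertices
of this $S_n$, and for the $h_i$ the barycentric coordinates of the map
$K\to S_n$. This proves \eqref{eq:partition}.

In the stream $\eta0^\omega$, choose $k'\geq|\eta|$ so large that
$r=\operatorname{rank}W_{k'}-\operatorname{rank}W_k$ exceeds $p$. Let
$\eta'=\eta0^j$ have length $k'+1$. The map $M_{k,k'}$ sends
$\inter\Pi(\eta',k')$ onto $\inter\Pi(\eta',k)$, so each $y_i$ has a preimage
$y_i'\in\inter\Pi(\eta',k')$. Then $F=\sum h_iy_i'$ maps $K$ into
$\inter\Pi(\eta',k')$, and $M_{k,k'}F=f$. By Lemma~\ref{lem:linear}(1), the map
$M_{k,k'}:W_{k'}\to W_k$ splits. So we may write $F=(f,E)$ with
$E:K\to\RR^r$. There is $\varepsilon>0$ such that changing $E$ uniformly by less
than $\varepsilon$ keeps $F(K)$ in $\inter\Pi(\eta',k')$.

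The $r$ coordinates of $E$ lie in the span of $h_1,\dots,h_p$, so there is a
unit vector $v_0\in\RR^r$ with $v_0\cdot E=0$. Since $r\geq2$, there are
primitive vectors $v\in\ZZ^r$ with $|v|$ arbitrarily large and $v/|v|$
arbitrarily close to $v_0$. (If $v_1,v_2$ belong to a basis of $\ZZ^r$, the
vectors $nv_1+v_2$ are primitive and their directions tend to that of $v_1$.)
For a suitable such $v$, the map
\[
E'=E+\frac{g-v\cdot E}{|v|^2}\,v
\]
is within $\varepsilon/2$ of $E$, and $v\cdot E'=g$. As $v$ is primitive, it is
the first row of a matrix in $GL_r(\ZZ)$. After this change of basis, the first
coordinate of $E'$ is $g$. Since $G$ is dense in $\Aff(K)$, we can replace the
other coordinates by sufficiently close elements of $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
Let $(g_n)$ witness that $G$ is $\dg$-effective, and represent elements of $G$
as integer combinations of the $g_n$.

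We claim that the conclusions of the two lemmas can be verified by a search
relative to $\dg$. The inclusion $f(K)\subset\inter\Pi(\eta,k)$ holds if and
only if there is a full-dimensional rational polytope in $V_k$ whose vertices
lie in $\inter\Pi(\eta,k)$ and whose facet inequalities hold strictly on $f(K)$.
The first requirement is recursively enumerable, since the $p_{k,c}$ are
computable. The second says that finitely many given elements of $G$ are
strictly positive. The polytopes $\Delta_{k,m}$ are rational. Finally, in
Lemma~\ref{lem:lift} we search over $j$, $k'$, the isomorphism and
$g_2,\dots,g_r$, so the identities $M_{k,k'}f'=f$ and $\area(f')=1$ hold by
construction. This proves the claim.

Fix $D\in\cantor$ of degree $\dg$, and start from the condition $(0,-1,1)$. A
condition $(\eta,k,f)$ determines maps $f_i=M_{i,k}f$ for $i\leq k$, which later
stages do not change. At stage $n$ we do three things.
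\begin{itemize}
\item Apply Lemma~\ref{lem:lift} with $g=g_n$.
\item Consider the first $n$ pairs $(i,\phi)$ in a fixed list of pairs of an
integer and an integer vector. Whenever $f_i$ is defined, $\phi$ represents a
homomorphism $W_i\to\ZZ$, and $\phi\circ f_i>0$ is confirmed within $n$ steps,
apply Lemma~\ref{lem:cut} to $\phi\circ M_{i,k}$.
\item Append $1^{1+D(n)}0$ to $\eta$. Runs of length $1$ or $2$ code no
instruction, so this acts like appending zeros, and we still have a condition.
\end{itemize}
The resulting stream $\rho$ is computable from $D$, and $D$ can be read from its
short runs of ones. So $\rho$ has degree $\dg$.

The maps $f_i$ are nonnegative and compatible, so they define a continuous
affine map $f:K\to F_\rho$. Their coordinates lie in $G$, and generate $G$ by
the first step. As $G$ separates the points of $K$, $f$ is injective.

Let $x\in F_\rho$. If $\phi:W_i\to\ZZ$ has $\phi\circ f_i>0$, the second step
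makes $\phi$ positive on $\Delta_{i,m}$ for infinitely many $m$. By
\eqref{eq:close}, $\phi(x_i)\geq0$. If $x_i$ were outside the compact convex set
$f_i(K)\subset V_i$, some such $\phi$ would be negative at $x_i$. So
$x_i\in f_i(K)$ for all $i$. The compact sets $f_i^{-1}(x_i)$ are then nonempty
and decreasing, and hence $x\in f(K)$.
\end{proof}

\section{Realizing hierarchies by subshifts of finite type}\label{S:sft}

In this section we enforce the hierarchies by local rules, without creating new
frequencies.

\begin{theorem}\label{thm:sft}
For $L_0$ large enough, there is an aperiodic $\ZZ^2$ SFT $U$ with polynomial
complexity which is a disjoint union of minimal subshifts $X_\rho$,
$\rho\in\cantor$, with the following properties.
\begin{enumerate}
\item An affine homeomorphism $M(X_\rho)\to F_\rho$ identifies $G(X_\rho)$ with
$G_\rho$.
\item $X_\rho$ is $(\deg_T\rho)$-effective, and
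$\Sp(X_\rho)=\cone{\deg_T\rho}$.
\end{enumerate}
The same holds with $\cantor$ replaced by any nonempty set $S\subseteq\cantor$
which is effectively closed. The set $S$ may depend on $L_0$, provided that it
is effectively closed uniformly in $L_0$.
\end{theorem}

Fix a machine which, given $L_0$, enumerates the complement of $S$ as a union of
cylinders. Call a binary word $\eta$ \textbf{admissible} if no prefix of $\eta$
is enumerated within $|\eta|$ steps. This can be tested in polynomial time, and
$\rho\in S$ if and only if all its prefixes are admissible. By the layout
$(\eta,a)$, where $|\eta|=k+1$, we mean the layout of $a\in A_{k+1}$ for streams
beginning with $\eta$. Its tiles are called the \textbf{children} of $a$.

\subsection{Labels}
Two tiles are \textbf{linked} across the right side of the first and the left
side of the second if the lower right corner of the first is the lower left
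corner of the second. They are linked across the top of the first and the bottom
of the second if the upper left corner of the first is the lower left corner of
the second.

The links inside a layout form a connected graph. Indeed, in a tiling of a
rectangle by rectangles, the lower left corner of any tile, unless it is the
lower left corner of the whole rectangle, is the lower right or upper left
corner of another tile.

Some children will be \textbf{marked} in Section~\ref{S:wiring}. They are blank
squares $(i,j)$ with $1<i,j<L$, and no two of them touch. The \textbf{address}
of an unmarked child of $(\eta,a)$ is $(\eta,a,z)$, where $z$ is the position of
its lower left corner. All marked children have the same address $(\eta,*)$.
These are the addresses of level $k$, for admissible $\eta$ of length $k+1$. An
address determines the type of the child, and we call $\eta$ its \textbf{word}.

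Let $b_k=\lceil\log_2L_k\rceil^2$. We code the addresses of level $k$, and the
tuples below, injectively by strings of $b_k$ bits beginning with $1$. Each side
$s$ of a child with address $\alpha$ carries a \textbf{message}
$\msg_s(\alpha)\in\{0,1\}^{b_k}$, given by the first case which applies:
\begin{itemize}
\item $(\eta,*,s')$, if this side is, or coincides with, side $s'$ of a marked
child;
\item $(\eta,\partial,e)$, if it lies on the boundary of the layout and has
length $e$;
\item $(\eta,a,z)$, if the child is linked across it to another child, where $z$
is the position of the common corner;
\item the zero string otherwise.
\end{itemize}

Let $\Gamma=\{0,1,\varnothing\}^4$, with coordinates indexed by the four sides.
We will define for every address a nonempty set $R(\alpha)\subset\Gamma$ of
\textbf{settings}. They will satisfy $\gamma_s=\varnothing$ exactly when
$\msg_s(\alpha)$ is zero. A \textbf{label} is a pair $(\alpha,\gamma)$ with
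$\gamma\in R(\alpha)$.

\begin{definition}
A tiling of the plane by labelled tiles of level $k$ is \textbf{valid} if,
whenever a tile has a nonzero message on a side $s$, it is linked across $s$ to
a tile which shows the same message and the same bit $\gamma_s$ on the opposite
side.
\end{definition}

The subshift $U$ is the set of valid tilings of level $0$, where each unit cell
records the label of its tile and its position in that tile. Clearly $U$ is an
SFT.

\subsection{The wiring}\label{S:wiring}
Fix a layout $(\eta,a)$ and write $b=b_{k+1}$. The children in the first $L$
rows or the first $L$ columns are called \textbf{cells}, and those in both form
the \textbf{processor}. A child which is not a cell has a single setting, with
$0$ on every side whose message is nonzero.

By (P3), all four messages of a cell are nonzero, so its set of settings is a
subset of $\{0,1\}^4$. By choosing these subsets we can make cells act as pieces
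of wire, crossings, forks, gates, constants or free inputs. Unused cells allow
only four zeros. A wire is \textbf{lit} when it carries $1$. The wiring has
three parts.

\subsubsection*{The computer}
Near the cell $(L/4,L/4)$ we draw the space-time diagram of a fixed universal
one-tape machine, with $\lfloor\sqrt L\rfloor$ steps and tape positions, as a
periodic array of copies of one fixed circuit. It runs a program $\mathsf e$ on
the input $(\mathsf e,L_0,k,\eta,a,w)$. Here $w\in\{0,1\}^b$ is free and the
rest consists of constants. The output consists of an acceptance bit, which is
required to be $1$, a string of $b$ bits for each side, and a \textbf{mask} of
$81$ bits indexed by $\Gamma$. We will choose $\mathsf e$ so that the following
holds.
\begin{enumerate}
\item[($\star$)] The computer accepts exactly when $w$ codes an address $\alpha$
of level $k+1$ whose type is $a$ and whose word extends $\eta$. It then outputs
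the four messages of $\alpha$ and the indicator function of $R(\alpha)$.
\end{enumerate}

\subsubsection*{The switch}
In this paragraph, coordinates are relative to a cell $(n,n)$ near the center of
the processor, with $4\mid n$. Enumerate $\Gamma$ as
$\gamma^0,\dots,\gamma^{80}$.
\begin{itemize}
\item For each $j$, the \textbf{loop} of $\gamma^j$ is a closed wire along the
boundary of $[4j,4j+1000]^2$. Different loops cross without interacting. The
mask bit of $\gamma^j$ comes down column $4j$ to the upper left corner of this
loop, meeting no other loop. That corner cell allows the loop to be lit only if
the mask bit is $1$.
\item Two \textbf{selector} wires run along rows $400$ and $404$, from column
$-10$ to column $330$, crossing the left side of every loop. The first must
carry $1$ at its left end and $0$ at its right end, and the second the opposite.
They are unchanged on crossing an unlit loop. At a lit loop, the first must pass
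from $1$ to $0$ and the second from $0$ to $1$. Thus exactly one loop is lit.
\item For each side $s$ of the layout, two straight wires, the \textbf{rails}
$(s,0)$ and $(s,1)$, run from that side to the common interior of the loops. The
left and right rails use rows $600$ and $604$, and end in columns $330$ and
$990$ respectively. The bottom and top rails are placed symmetrically. Each rail
crosses each loop once. At its crossing with the loop of $\gamma$ we require
that, if the loop is lit, then the rail $(s,i)$ is lit exactly when
$\gamma_s=i$.
\end{itemize}
The use of two rails for one bit is the dual-rail encoding familiar from circuit
design.

\subsubsection*{The connections}
Wires carry the mask to the switch. They also carry the $i$th output bit for
side $s$ to the $4i$th cell along side $s$ of the layout, counted from the
bottom or the left, and out through that side. We give each of these $4b+81$
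wires a bounded number of its own rows and columns, with indices divisible by
$4$, so that wires meet only at crossings. All bends and crossings lie in the
interior of the processor. Apart from delivering the mask, these wires meet the
switch only by passing straight across both rails of a side, away from the
loops. \emph{The cells where they cross a rail are the marked children.} All
marked cells have the settings of a crossing, so $R(\eta,*)$ is well defined.

We will use the following feature of the wiring.
\begin{enumerate}
\item[(B)] A child along the boundary of the layout either has only zero bits,
or carries one straight wire perpendicular to the boundary. The corner children
have only zero bits.
\end{enumerate}

It remains to choose $\mathsf e$, which we do by the method of \cite{DRS}.
Regard $\mathsf e$ as a parameter. The definitions above then specify the
addresses, messages and settings at all levels. At level $k+1$ they can be
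computed in time polynomial in $|\mathsf e|+\log L_k$. This follows from (P5)
and from the form of the wiring, which consists of a periodic array with a short
input, a switch of constant size, and $O(b_{k+2})$ wires with boundedly many
bends. In particular, finding the settings of a cell does not require running
$\mathsf e$.

Let $\mathsf e_0$ be a program which, on input $(\mathsf e,L_0,k,\eta,a,w)$,
carries out ($\star$) for the labels defined with parameter $\mathsf e$. Take
$\mathsf e=\mathsf e_0$. The running time on the universal machine is bounded by
a polynomial in $\log L_k$ which depends on neither $L_0$ nor $k$. So for $L_0$
large, the computation ends within $\lfloor\sqrt{L_k}\rfloor$ steps and the
wiring fits in the processor, for every $k$. Then ($\star$) holds.

\begin{lemma}\label{lem:expand}
The assignments of settings to the children of $(\eta,a)$ which agree across
links correspond bijectively to the labels $(\alpha,\gamma)$ of level $k+1$
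whose type is $a$ and whose word extends $\eta$. Along side $s$ of the layout,
the bits at positions $4,8,\dots,4b$ spell $\msg_s(\alpha)$, the rail $(s,i)$ is
lit exactly when $\gamma_s=i$, and all other bits are $0$.
\end{lemma}
\begin{proof}
By ($\star$), $w$ must code such an address $\alpha$, and this determines all
bits of the computer and the connections. Exactly one loop is lit, and it may be
the loop of any $\gamma\in R(\alpha)$ and of no other. This determines all bits
of the switch.
\end{proof}

We call this labelled layout the \textbf{expansion} of $(\alpha,\gamma)$.

\subsection{The structure of valid tilings}

\begin{lemma}\label{lem:group}
A valid tiling of level $k$ is edge-to-edge, and all its tiles have the same
word. It is obtained by expansion from a unique labelled tiling of level $k+1$,
which is valid and is given by a computable local rule.
\end{lemma}
\begin{proof}
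Take a tile with address $(\eta,a,z)$, and place a copy of the layout $(\eta,a)$
so that this tile is at position $z$. The message on a link between unmarked
children determines the addresses of both. The unmarked children are connected
by links, since a path can go around any marked child. So they are all present
in the tiling, with the right addresses.

The message $(\eta,*,\mathrm{left})$ occurs on a left side only for the address
$(\eta,*)$, and on a right side only for the left neighbor of a marked child.
Hence the marked children are present too, and every tile with address
$(\eta,*)$ belongs to such a copy. Two copies which share a tile share an
unmarked one, and so coincide. Thus the tiles are partitioned into layouts in a
unique way, and Lemma~\ref{lem:expand} gives each layout a label. This rule is
local and computable.

A side of a child lying on the boundary of its layout has a message
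$(\eta,\partial,e)$. So it coincides with a side of a boundary child of another
layout, with the same word and the same bit. Both children are plain by (P1).
Therefore the tiling is edge-to-edge, and its word is constant.

It remains to prove validity at level $k+1$. Let $T$ be a tile of that level
with a nonzero message on, say, its right side. Since the message begins with
$1$, the lowest $1$ along this side is at position $4$. Let $y$ be its height in
the plane. It faces a $1$ on the left side of a tile $T'$. A side with zero
message shows no $1$, so the left message of $T'$ is nonzero. The lowest $1$ on
that side is then also at position $4$, at some height $y'\leq y$. It faces in
turn a $1$ on the right side of a tile $T''$.

All ones on a vertical side lie within distance $L^2$ of its lower end. So the
lower right corners of $T$ and $T''$ are within $3L^2<L_{k+1}$ of each other,
which forces $T''=T$. Hence $y'\geq y$, and so $y'=y$. It follows that $T$ and
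$T'$ are linked. Their first $L$ rows now face each other, so their messages and
rails agree.
\end{proof}

By induction, every $x\in U$ has valid tilings of all levels. Their words are
the prefixes of a single stream $\rho\in S$, and we let $X_\rho$ be the set of
points with stream $\rho$. This is a $(\deg_T\rho)$-effective subshift, and each
of its points computes $\rho$. A period of $x$ preserves the set of lower left
corners of level $k$, which is $L_k$-separated, for every $k$. So $U$ is
aperiodic.

Say that a labelled patch is \textbf{good} if its word is constant and the
validity rule holds at every side not contained in its outer boundary.

\begin{lemma}\label{lem:good}
The expansion of a good patch is a good patch.
\end{lemma}
\begin{proof}
The rule holds inside each layout by Lemma~\ref{lem:expand}. Where two tiles $T$
and $T'$ meet, (P1) shows that their children meet along full sides, and these
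children show the same message. Suppose one of two facing children, say the
child of $T$, shows the bit $1$. Then that side of $T$ has a nonzero message,
and the child is among the first $L$ along it. So $T'$ is the tile linked to $T$
across that side. By Lemma~\ref{lem:expand}, the other child shows $1$ as well.
\end{proof}

\begin{lemma}\label{lem:spectrum}
For $\rho\in S$, $\Sp(X_\rho)=\cone{\deg_T\rho}$. In particular, $X_\rho$ is
nonempty.
\end{lemma}
\begin{proof}
We have seen that every point computes $\rho$. Let $y\in\cantor$ compute $\rho$.
In the layout of $Q_{k+1,1}$, the child $(2L-y_k,2L)$ is blank and is not a
cell, so it has a single possible label $\lambda_k$. Thus $\lambda_k$ occurs at
that position in the expansion of $\lambda_{k+1}$. A single tile is a good
patch, so by Lemma~\ref{lem:good} the iterated expansions of the $\lambda_k$ are
good patches of level $0$. Nested in this way, with $\lambda_0$ at the origin,
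they cover the plane and define a point of $X_\rho$. This point is computable
from $y$, and $y$ can be read from the addresses of the tiles containing the
origin.
\end{proof}

\subsection{Counting labels}
From now on we fix $\rho\in S$, and consider only labels whose words are
prefixes of $\rho$. The switch and the marked cells were designed for the next
lemma.

\begin{lemma}\label{lem:balance}
Let $(\alpha,\gamma)$ be a label of level $k+1$ and of type $a$.
\begin{enumerate}
\item The multiset of pairs (type, setting) in its expansion depends only on
$\alpha$.
\item The vector counting the labels in its expansion has the form
$\Phi(\alpha)+\Psi(a,\gamma)$, for some functions $\Phi$ and $\Psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
The addresses of the children depend only on $a$. The settings of the children
outside the switch depend only on $\alpha$.

The marked cells come in pairs, where one wire, whose bit depends only on
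$\alpha$, crosses the two rails of a side $s$. Exactly one of these rails is lit
if $\msg_s(\alpha)$ is nonzero, and neither is lit otherwise. The two cells have
the same address. So the multiset of labels of the marked cells depends only on
$\alpha$.

(1) Fix $\alpha$, and identify the setting of a cell with its set of lit sides.
The lit part of the switch consists of:
\begin{itemize}
\item one loop;
\item one rail for each side with nonzero message, which crosses the loop once
and has one free end;
\item the part of the first selector wire to the left of the loop, and the part
of the second to the right of the loop's left side, each with one free end and
one junction with the loop.
\end{itemize}
The loops are translates of one another. The two rails of a side have the same
length and pass through cells of the same types, with the same number of marked
cells. The total length of the two lit selector parts is constant. All cells of
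the switch are blank, except possibly for straight pieces of rail outside the
processor. So, among the unmarked cells of each type, the numbers of straight
pieces, corners, crossings, junctions and free ends of each orientation do not
depend on $\gamma$. Lastly, the upper left corner of the lit loop receives the
mask bit $1$, and so do exactly $|R(\alpha)|-1$ corners of unlit loops. The
remaining cells have only zeros, and their number of each type is then also
independent of $\gamma$.

(2) The setting of an unmarked cell of the switch depends only on $\gamma$,
unless the cell is the upper left corner of a loop. Write
$\lambda_\delta(i,j)$ for the count vector of that corner of the loop of
$\delta$, when the mask bit is $i$ and the loop carries $j$. These corners
contribute
\[
\sum_{\delta\in\Gamma}\lambda_\delta\big(1_{R(\alpha)}(\delta),0\big)
\ +\ \big(\lambda_\gamma(1,1)-\lambda_\gamma(1,0)\big),
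\]
which has the required form. So do all the other contributions.
\end{proof}

\begin{corollary}\label{cor:three}
The number of occurrences of a label of level $k$ in a labelled tile of level
$k+3$ depends only on the type of that tile.
\end{corollary}
\begin{proof}
Let $(\alpha,\gamma)$ be a label of level $k+2$, whose children have labels
$(\alpha_i,\gamma_i)$ and types $a_i$. By Lemma~\ref{lem:balance}(2), the labels
of level $k$ inside it are counted by
\[
\sum_i\Phi(\alpha_i)+\sum_i\Psi(a_i,\gamma_i).
\]
The first sum depends only on the type of $\alpha$. By
Lemma~\ref{lem:balance}(1), applied one level higher, the second depends only on
$\alpha$. So the count is determined by the address $\alpha$. The addresses of
the children of a tile of level $k+3$ are determined by its type.
\end{proof}

To pass from labels to arbitrary patterns, we show that labels force their
border, in the sense of Kellendonk \cite{Kel}.

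\begin{lemma}\label{lem:border}
For $x\in X_\rho$ and $z\in\ZZ^2$, the pattern of $x$ on $z+[0,L_k)^2$ is
determined by the label of the tile $T$ of level $k+2$ containing the unit cell
$z$, and by the position of $z$ in $T$.
\end{lemma}
\begin{proof}
The label determines everything inside $T$. Consider the tiles of level $k+1$
outside $T$ which touch $T$. If one of them shares a segment with $T$, then by
(P1) and Lemma~\ref{lem:group} it is plain, has thickness $L_{k+1}$, and shares
a full side with a child of $T$. There remains one tile diagonally opposite each
corner of $T$. The tiling of level $k+2$ is edge-to-edge, so this corner is an
endpoint of an edge of the parent of that tile, and the tile is blank by (P1).
Thus the types and positions of all these tiles are determined. So are the
addresses of their children.

Now consider the tiles of level $k$ outside $T$ which touch $T$. Each lies along
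the boundary of its parent. By (B), it either has only zero bits or carries a
straight wire, whose bit is the one shown by the facing tile inside $T$. So its
label is determined. These tiles cover all cells outside $T$ within
$\ell^\infty$-distance $L_k$ of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sft}]
Aperiodicity and (2) have been proved.

\emph{Minimality.} Take a pattern occurring in a point of $X_\rho$. By
Lemma~\ref{lem:border}, it is forced by some label $\lambda$, of some level $j$,
which occurs in that point. This occurrence lies in a tile of level $j+3$, say
of type $a$. By Corollary~\ref{cor:three}, $\lambda$ occurs in every tile of
type $a$. By (P2), every point of $X_\rho$ contains such a tile. So $X_\rho$ is
minimal.

\emph{Complexity.} There are at most $L_{k+3}^{23}$ pairs consisting of a label
of level $k+2$, with any word, and a position in its tile. If
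$L_{k-1}<n\leq L_k$, Lemma~\ref{lem:border} gives
$c_n(U)\leq L_{k+3}^{23}\leq n^{23\cdot10^8}$.

\emph{Measures.} For $a\in A_k$, let $B_{k,a}\subset X_\rho$ be the clopen set
of points having a tile of level $k$ and type $a$ with lower left corner at the
origin. For $\mu\in M(X_\rho)$, put $x^\mu_k(a)=\mu(B_{k,a})$. Each unit cell
lies in exactly one tile of each level, and each tile has exactly one parent. So
invariance gives $x^\mu\in F_\rho$. The map $\mu\mapsto x^\mu$ is continuous and
affine.

Define the frequency of a label in the same way. By Lemma~\ref{lem:border}, the
measure of a cylinder is, for large $k$, an integer combination of frequencies
of labels of level $k+2$. By Corollary~\ref{cor:three}, each of these is an
integer combination of the numbers $x^\mu_{k+5}(a)$. The coefficients do not
depend on $\mu$. Hence $\mu\mapsto x^\mu$ is injective, and $G(X_\rho)$ is
generated by the functions $\mu\mapsto x_k^\mu(a)$.

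It remains to prove surjectivity. Let $x\in F_\rho$. For each $m$ and
$a\in A_m$, choose $y_a\in B_{m,a}$, which is possible by (P2). Set
\[
\nu_m=\sum_{a\in A_m}x_m(a)\sum_{z\in a}\delta_{\sigma^zy_a},
\]
where $z$ runs over the unit cells of $a$. This is a probability measure, and
$\nu_m(B_{k,a'})=x_k(a')$ for all $k\leq m$ and $a'\in A_k$. Since tiles of
level $m$ have sides at least $L_m$, any limit point $\mu$ of $(\nu_m)$ is
invariant. It satisfies $x^\mu=x$.
\end{proof}

\section{The classification and its consequences}\label{S:final}

\thmMain
\begin{proof}
Let $G$ be an effective reduced dimension group. For every large $L_0$,
Theorem~\ref{thm:stream} gives a computable stream $\rho$ with $G_\rho\cong G$.
Its proof is a single algorithm with $L_0$ as an input. So $S=\{\rho\}$ is
effectively closed uniformly in $L_0$. For $L_0$ large enough,
Theorem~\ref{thm:sft} gives an aperiodic SFT with polynomial complexity which
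equals $X_\rho$. It is therefore minimal, and $G(X_\rho)\cong G$. Being infinite
and minimal, it is a Cantor set.

This proves the last assertion. With Theorem~\ref{thm:gmps}, it also shows that
(2) implies (3). Clearly (3) implies (1), and (1) implies (2) by
Lemma~\ref{lem:necessary} and Theorem~\ref{thm:gmps}.
\end{proof}

\corFreq
\begin{proof}
The reduced dimension groups with a single state are the countable dense
subgroups of $\RR$ containing $1$, and two of them are isomorphic only if they
are equal. Suppose $(g_i)$ witnesses that such a group is effective. Then the
true inequalities $qg_i-p>0$ and $p-qg_i>0$, with $p,q\in\ZZ$, can be
enumerated, so the $g_i$ are uniformly computable. Conversely, strict positivity
of a computable real is recursively enumerable. The first assertion now follows
from Theorem~\ref{thm:main}.

It is classical that $G(S_\alpha)=\ZZ+\alpha\ZZ$, and this group is effective
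exactly when $\alpha$ is computable. Finally,
$\Sp(S_\alpha)=\cone{\deg_T\alpha}$ by \cite[Section 2.5]{PV}.
\end{proof}

\corSimplex
\begin{proof}
Let $X$ be an SFT, and embed $M(X)$ in $[0,1]^\NN$ by listing the measures of
all cylinders. The image is defined by a computable list of rational affine
equations, expressing total mass one, additivity, invariance, and the vanishing
of the forbidden patterns. So it is effectively closed.

Conversely, let $K\subset[0,1]^\NN$ be an effectively closed Choquet simplex.
Let $G$ consist of the restrictions to $K$ of the affine functions of finitely
many coordinates with rational coefficients. The restrictions of continuous
affine functions on $\RR^\NN$ are dense in $\Aff(K)$
\cite[Corollary I.1.5]{Alf}, so $G$ is a reduced dimension group with state
space $K$. By compactness, strict positivity on $K$ is recursively enumerable.
So $G$ is effective, and Theorem~\ref{thm:main} gives a minimal SFT $X$ with
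$G(X)\cong G$. Passing to states, $M(X)$ is affinely homeomorphic to $K$.
\end{proof}

For example, some minimal $\ZZ^2$ SFT has the same simplex of invariant measures
as the full shift, namely the Poulsen simplex.

\thmUniversal
\begin{proof}
Let $U$ be given by Theorem~\ref{thm:sft} with $S=\cantor$. Its minimal
subsystems are the $X_\rho$. If $G(Y)$ is $\dg$-effective,
Theorem~\ref{thm:stream} gives $\rho$ of degree $\dg$ with $G_\rho\cong G(Y)$.
Then $X_\rho$ has spectrum $\cone{\dg}$, and it is orbit equivalent to $Y$ by
Theorem~\ref{thm:gmps}.

Conversely, suppose $X_\rho$ has spectrum $\cone{\dg}$ and is orbit equivalent
to $Y$. Then $\rho$ has degree $\dg$, so $X_\rho$ is $\dg$-effective. By
Lemma~\ref{lem:necessary}, so is $G(Y)\cong G(X_\rho)$. The last assertion holds
because $G(Y)$ is countable, and hence $\dg$-effective for some $\dg$.
\end{proof}

\end{document}
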